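\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\newtheorem{problem}[definition]{Problem}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\R}{\mathbf R}
\renewcommand{\H}{\mathbf H}
\newcommand{\HS}[1]{\left\|#1\right\|_{\mathrm{HS}}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hdim}{Hdim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\supp}{supp}

\title{Hausdorff dimension, Kleinian groups of a fixed isomorphism type and the gap problem}
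\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how large the limit set of a discrete subgroup of $\Isom\H^d$ can be once its isomorphism type is fixed. For $d\geq4$ and $\Gamma$ word hyperbolic, we prove that the critical exponents of all discrete faithful representations of $\Gamma$, lattices excepted, stay bounded away from $d-1$. The same holds when $\Gamma$ is isomorphic to a geometrically finite group. This answers positively the gap problem for a fixed group, stated in Kapovich's survey of higher dimensional Kleinian groups. It follows from an isoperimetric inequality in which the fundamental group contributes only an additive constant.
\end{abstract}

\section{Introduction}

This paper is about the Hausdorff dimension of limit sets along an arbitrary, possibly diverging, sequence of representations of a fixed group into $\Isom\H^d$.

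A discrete subgroup $\Gamma<\Isom\H^d$ has a limit set $\Lambda_\Gamma\subset\partial\H^d$ and a critical exponent
$$
\delta(\Gamma)=\inf\Big\{s>0 \ \Big|\ \sum_{\gamma\in\Gamma}e^{-s\,d(o,\gamma o)}<\infty\Big\}\leq d-1,
$$
where $o\in\H^d$ is a base point. When $\Gamma$ is convex cocompact, we have $\delta(\Gamma)=\Hdim\Lambda_\Gamma$, see \cite{Sul79}. Lattices have exponent $d-1$. A classical result of Sullivan and Tukia gives a converse.

\begin{theorem}[\cite{Sul84,Tuk84}]\label{thm:ST}
A geometrically finite subgroup $\Gamma<\Isom\H^d$ which is not a lattice satisfies $\delta(\Gamma)<d-1$.
\end{theorem}

The \emph{gap problem}, which Kapovich attributes to L.~Bowen, asks to what extent this inequality is uniform. Its first part concerns Schottky groups. We are interested in the second part.

\begin{problem}[{\cite[Problem 10.27, part 2]{Kap08}}]\label{pb:gap}
Let $d\geq4$. Let $\Gamma_j<\Isom\H^d$ be a sequence of convex cocompact groups, all isomorphic to a fixed group, with $\Lambda_{\Gamma_j}\neq\partial\H^d$. Is it true that
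$$\limsup_j\ \Hdim\Lambda_{\Gamma_j}<d-1\ ?$$
\end{problem}

One cannot simply apply Theorem \ref{thm:ST} to a limit of the $\Gamma_j$. The sequence may diverge and, when it converges, its limit need not be geometrically finite.

Let us call an abstract group \emph{admissible} in dimension $d$ if it is word hyperbolic, or if it is isomorphic to a geometrically finite subgroup of $\Isom\H^n$ for some $n$, or if $d=4$ and it is finitely presented. Our main result makes no finiteness assumption on the representations.

\begin{theorem}[Gap for a fixed group]\label{thm:gap}
Let $d\geq4$ and let $\Gamma$ be admissible in dimension $d$. There exists $\epsilon=\epsilon(\Gamma,d)>0$ such that, for every discrete and faithful representation $\rho:\Gamma\to\Isom\H^d$, either $\rho(\Gamma)$ is a lattice or
$$\delta(\rho(\Gamma))\leq d-1-\epsilon.$$
\end{theorem}

\begin{corollary}\label{cor:gap}
Problem \ref{pb:gap} has a positive answer in every dimension $d\geq4$.
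\end{corollary}

The theorem already has content for a single representation: when $d\geq4$, a discrete subgroup of $\Isom\H^d$ which is word hyperbolic and has exponent $d-1$ is a lattice.

\begin{remark}
Uniform gaps have been obtained before for special classes of groups. Phillips and Sarnak \cite{PS85} for $d\geq4$, and Doyle \cite{Doy88} for $d=3$, treated classical Schottky groups. In quaternionic and octonionic hyperbolic spaces, Corlette \cite{Cor90} proved a gap by means of property (T), which is not available here.

The closest earlier work is that of Bowen \cite{Bow15}, who introduced $L^2$-Betti numbers into the question. For \emph{even} $d\geq4$, he proved a gap under a vanishing condition on the middle dimensional homology of the subgroups of $\Gamma$. Free groups, for instance, satisfy this condition. Theorem \ref{thm:gap} has no such condition and holds in odd dimensions, where all the $L^2$-Betti numbers of $\H^d$ vanish. For free groups our constant does not depend on the rank, so the proof also covers the first part of the gap problem, see Remark \ref{rem:free}.
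\end{remark}

\subsection{Three examples}

The following known examples show the role of the hypotheses. We use the formula of Sullivan \cite[Theorem 2.17]{Sul87} for the bottom of the spectrum of $M=\Gamma\backslash\H^d$, with $\delta=\delta(\Gamma)$:
\begin{equation}\label{eq:sullivan}
\lambda_0(M)=\begin{cases}\delta(d-1-\delta)&\text{if }\delta\geq (d-1)/2,\\ (d-1)^2/4&\text{otherwise.}\end{cases}
\end{equation}

\begin{example}[Dimension three]
Along a sequence of quasi-Fuchsian groups converging to a geometrically infinite surface group, the Hausdorff dimension of the limit set tends to $2$, see \cite{BJ97}. Theorem \ref{thm:gap} is therefore false for $d=3$.
\end{example}

\begin{example}[Varying the group]
In every dimension there is a closed hyperbolic manifold containing a non-separating, two-sided, totally geodesic hypersurface \cite{Mil76}. Cut it open and glue $k$ copies in a row. One gets the convex core of a convex cocompact manifold whose $\lambda_0$ tends to $0$ as $k\to\infty$. So $\epsilon$ has to depend on $\Gamma$.
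\end{example}

\begin{example}[A fibration in dimension five]\label{ex:IMM}
Italiano, Martelli and Migliorini \cite{IMM23} constructed a finite volume hyperbolic $5$-manifold which fibers over the circle. The corresponding infinite cyclic cover has $\lambda_0=0$, so the group of the fiber has exponent $4$. This group has a finite classifying space. Hence, for $d=5$, admissibility cannot be replaced by a homological finiteness condition.
\end{example}

\subsection{An isoperimetric inequality}

By a \emph{domain} in a manifold we mean a compact submanifold of codimension $0$ with smooth boundary, not necessarily connected. We deduce Theorem \ref{thm:gap} from the next statement.

\begin{theorem}[Isoperimetric inequality]\label{thm:iso}
For each $d\geq4$ there is a constant $C=C(d)>0$ with the following property. For each torsion-free group $\Gamma$, admissible in dimension $d$, there is $\kappa=\kappa(\Gamma,d)\geq0$ such that
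$$\vol U\leq C\area\partial U+\kappa$$
for every complete hyperbolic $d$-manifold $M$ with $\pi_1M\simeq\Gamma$ and every domain $U\subset M$.
\end{theorem}

Since $C$ does not depend on the group, there is a universal gap at infinity.

\begin{corollary}\label{cor:ess}
For each $d\geq4$ there is $h_d>0$ with the following property. If $M$ is a complete hyperbolic $d$-manifold of infinite volume whose fundamental group is admissible in dimension $d$, then the essential spectrum of its Laplacian is contained in $[h_d^2/4,\infty)$.
\end{corollary}

\subsection{Counting cycles on four dimensional leaves}

To prove Theorem \ref{thm:iso}, we intersect the preimage of $U$ in $\H^d$ with all the totally geodesic copies of $\H^4$, which we call \emph{leaves}. We then count, in the sense of von Neumann dimension, the square summable $2$-cycles of the leaves which are supported over $U$. There are two steps.
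\begin{enumerate}
\item The second $L^2$-Betti number of $\H^4$ is positive. Hence the harmonic parts of these cycles have a total size at least proportional to $\vol U$, up to a boundary term. This is Section \ref{sec:count}.
\item Each of these cycles is homologous to the projection, on its leaf, of a cycle made of geodesic triangles of $\H^d$ which belong to finitely many $\Gamma$-orbits. Hyperbolicity of $\Gamma$ bounds the total weight of the triangles used for one cell of a leaf. Whatever the representation, a geodesic triangle has area at most $\pi$. It follows that its projection is small, except on a set of leaves of bounded measure. This exceptional set produces the constant $\kappa$. This is Section \ref{sec:iso}.
\end{enumerate}

Several ingredients come from earlier work. Opposing $L^2$-homology to a small Cheeger constant is the idea of \cite{Bow15}. Counting dimensions across two commuting actions is Gaboriau's method \cite{Gab02}. The bounded weights are provided by Mineyev's bicombing \cite{Min01}. Both the bound $\pi$ and the bicombing have been used to compare the volume of a compact quotient with the complexity of its group, by Cooper \cite{Coo99} and by Lazarovich \cite{Laz23} respectively.

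\tableofcontents

\section{Chains and models of groups}\label{sec:models}

This section isolates the property of admissible groups that we need. It does not involve the representation $\rho$.

\subsection{Alternating chains and Whitney forms}

For a set $X$, let $C_k(X)=\bigwedge^{k+1}\R[X]$ be the space of finite real combinations of oriented simplices $x_0\wedge\dots\wedge x_k$. It carries the usual boundary operator $\partial$ and the $\ell^1$-norm $\|\cdot\|_1$. For a simplicial complex $T$, we view its simplicial chains $C_k(T)$ as chains on its set of vertices.

By a \emph{chain map} we always mean a family of linear maps in degrees $0$, $1$ and $2$, which commutes with $\partial$ and preserves the sum of the coefficients in degree $0$. Any map between sets induces a chain map.

We use the Klein model of $\H^n$, in which geodesic simplices are affine simplices. The following construction goes back to Whitney \cite{Whi57}.

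\begin{lemma}\label{lem:whitney}
Let $\mathcal C\subset\H^n$ be convex. Let $(\varphi_v)_{v\in V}$ be a locally finite smooth partition of unity on a neighborhood of $\mathcal C$, with $\sum_v|d\varphi_v|\leq L$ on $\mathcal C$. For $k\leq2$ and $\tau$ the geodesic simplex with vertices $x_0,\dots,x_k\in\mathcal C$, set
$$
I(x_0\wedge\dots\wedge x_k)=\sum_{(v_0,\dots,v_k)\in V^{k+1}}\Big(\int_\tau\varphi_{v_0}\,d\varphi_{v_1}\wedge\dots\wedge d\varphi_{v_k}\Big)\,v_0\wedge\dots\wedge v_k .
$$
Then $I:C_*(\mathcal C)\to C_*(V)$ is a chain map, and
$$\|I(x_0\wedge\dots\wedge x_k)\|_1\leq L^k\vol_k(\tau).$$
A simplex $v_0\wedge\dots\wedge v_k$ occurs in this chain only if the supports of the $\varphi_{v_j}$ have a common point in $\tau$.
\end{lemma}

\begin{proof}
The formula is alternating in the $x_j$, and the last two assertions can be read on it. Apply $\partial$ to the sum. Since $\sum_vd\varphi_v=0$, the terms where a vertex $v_j$ with $j\geq1$ is removed add up to zero. Since $\sum_v\varphi_v=1$, what remains is
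$$\sum_{(v_1,\dots,v_k)}\Big(\int_\tau d\varphi_{v_1}\wedge\dots\wedge d\varphi_{v_k}\Big)\,v_1\wedge\dots\wedge v_k.$$
By the Stokes formula, this is $I(\partial(x_0\wedge\dots\wedge x_k))$.
\end{proof}

\subsection{Bounded models}

\begin{definition}\label{def:model}
A \emph{model} of a countable torsion-free group $\Gamma$ consists of
\begin{itemize}
\item a countable $\Gamma$-set $V$ with virtually abelian stabilizers;
\item a finite list $\Delta_1,\dots,\Delta_m$ of oriented $2$-simplices on $V$;
\item a $\Gamma$-equivariant chain map $q:C_*(\Gamma)\to C_*(V)$,
\end{itemize}
such that each $q(\gamma_0\wedge\gamma_1\wedge\gamma_2)$ is a finite sum $\sum_{\gamma,i}c_{\gamma,i}\,\gamma\Delta_i$. For $K\geq1$, the model is \emph{$K$-bounded} if one can always choose $\sum_{\gamma,i}|c_{\gamma,i}|\leq K$. It is \emph{bounded} if this holds for some $K$.
\end{definition}

A torsion-free group acts freely on its non-empty finite subsets. So $C_k(\Gamma)$ is a free $\R[\Gamma]$-module with a basis of simplices. By choosing the coefficients $c_{\gamma,i}$ on such a basis, we lift $q$ in degree $2$ to an equivariant linear map
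\begin{equation}\label{eq:lift}
\widetilde q:C_2(\Gamma)\to\R[E],\qquad E=\Gamma\times\{1,\dots,m\}.
\end{equation}
For a $K$-bounded model, we choose it so that $\|\widetilde q(\gamma_0\wedge\gamma_1\wedge\gamma_2)\|_1\leq K$.

\begin{theorem}[{\cite[Theorem 10]{Min01}}]\label{thm:mineyev}
Let $\Gamma$ be word hyperbolic. One can assign to each pair $a,b\in\Gamma$ a finitely supported $1$-chain $q[a,b]$ of the Cayley graph, with boundary $b-a$, in an equivariant and antisymmetric way, so that
$$\sup_{a,b,c\in\Gamma}\|q[a,b]+q[b,c]+q[c,a]\|_1<\infty.$$
\end{theorem}

\begin{proposition}\label{prop:models}
Let $\Gamma$ be torsion-free.
\begin{enumerate}
\item If $\Gamma$ is finitely presented, it has a model with $V=\Gamma$.
\item If $\Gamma$ is word hyperbolic, it has a bounded model with $V=\Gamma$.
\item If $\Gamma$ is a geometrically finite subgroup of $\Isom\H^n$, it has a bounded model.
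\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Point 1.} Fix a finite presentation. The loop $1=x_0,x_1,\dots,x_l=1$ given by a relator is the boundary of $\sum_jx_0\wedge x_j\wedge x_{j+1}$. Let the $\Delta_i$ be the non-zero simplices which arise in this way. Then every $1$-cycle of the Cayley graph bounds a finite combination of the $\gamma\Delta_i$. Let $q$ be the identity in degree $0$. On a basis of $C_1(\Gamma)$, define $q$ by choosing paths in the Cayley graph. For $\sigma$ in a basis of $C_2(\Gamma)$, let $q(\sigma)$ be a combination of the $\gamma\Delta_i$ with boundary $q(\partial\sigma)$.

\textbf{Point 2.} We proceed in the same way, with $q(a\wedge b)=q[a,b]$ given by Theorem \ref{thm:mineyev}. The cycles $z=q(\partial\sigma)$ then have bounded norm. Orient the edges in the support of $z$ so that their coefficients are positive. This support contains a directed simple loop, and we subtract the largest multiple of it which keeps the coefficients non-negative. Iterating, we write $z=\sum_jt_jl_j$, with $t_j>0$, simple loops $l_j$ and $\sum_jt_j\|l_j\|_1=\|z\|_1$. By the linear isoperimetric inequality of $\Gamma$, each $l_j$ bounds a combination of the $\gamma\Delta_i$ whose total weight is at most a constant times $\|l_j\|_1$. So $z$ has a filling of bounded total weight.

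\textbf{Point 3.} If $\Gamma$ is elementary, it is virtually abelian and we take for $V$ a single point. Otherwise, let $\mathcal C\subset\H^n$ be the convex hull of the limit set. By geometric finiteness \cite{Bow93}, there is an invariant family of open horoballs $B_\xi$, centered at the parabolic points and with disjoint closures, such that $\Gamma$ acts cocompactly on $\mathcal C\setminus\bigcup_\xi B_\xi$. Let $V$ be the disjoint union of $\Gamma$ and of the set of parabolic points.

Choose an equivariant family $(\psi_v)_{v\in V}$ of smooth non-negative functions as follows. The function $\psi_\xi$ depends only on a Busemann function at $\xi$ and is positive exactly on $B_\xi$. The function $\psi_1$ has compact support, and is positive on a set whose translates cover $\mathcal C\setminus\bigcup_\xi B_\xi$. Then $\varphi_v=\psi_v/\sum_w\psi_w$ is a locally finite partition of unity near $\mathcal C$. The invariant continuous function $\sum_v|d\varphi_v|$ vanishes outside $\Gamma\cdot\supp\psi_1$, so it is bounded on $\mathcal C$ by some $L$.

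Let $q$ be the composition of an orbit map $\Gamma\to\mathcal C$ with the map $I$ of Lemma \ref{lem:whitney}. It sends each $2$-simplex to a chain of norm at most $\pi L^2$. If the supports of three distinct functions $\psi_v$ have a common point, one of the three indices lies in $\Gamma$. As $\supp\psi_1$ meets only finitely many other supports, there are finitely many orbits of such triples. We take the $\Delta_i$ to represent them.
\end{proof}

Admissible groups are finitely presented (see \cite{Bow93} for geometrically finite groups). So a torsion-free admissible group always has a model with $V=\Gamma$, and it has a bounded model when $d\geq5$.

\section{Cycles on the leaves}\label{sec:count}

From now on, $d\geq4$ and $G=\Isom\H^d$. We normalize the Haar measure $\mu$ so that its image under $g\mapsto go$ is the Riemannian volume. Since $G$ is unimodular, the same is true for $g\mapsto gx$ and for $g\mapsto g^{-1}x$, for any $x\in\H^d$. In this section, $\Gamma<G$ is any discrete torsion-free subgroup.

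\subsection{An auxiliary lattice}\label{sec:lattice}

Write $\H^4=\H^d\cap\R^4$ in the Klein model. Fix a closed orientable hyperbolic $4$-manifold $\Theta\backslash\H^4$, and view $\Theta$ as a subgroup of $G$ through the standard inclusion of $\Isom\H^4$. Lift a smooth triangulation of this manifold to a triangulation $T$ of $\H^4$. Let $T^k$ be the set of its $k$-simplices, oriented in a $\Theta$-invariant way. These choices depend only on $d$.

The boundary maps are bounded operators between the Hilbert spaces $\ell^2T^k$. Let $B_k\subset\ell^2T^k$ be the closure of the image of $\partial$. Let $\mathcal H\subset \ell^2T^2$ be the orthogonal complement of $B_2$ in $\ker\partial$. We write $P_W$ for the orthogonal projection on a closed subspace $W$, and set
$$
t=\#(\Theta\backslash T^2),\qquad \beta_k=\sum_{\sigma\in\Theta\backslash T^k}\|P_{B_k}\sigma\|^2,\qquad b=\sum_{\sigma\in\Theta\backslash T^2}\|P_{\mathcal H}\sigma\|^2 .
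$$
Thus $\beta_k$ and $b$ are von Neumann dimensions over $\Theta$, and $b$ is the second $L^2$-Betti number of $\Theta\backslash\H^4$. We need two classical facts:
\begin{equation}\label{eq:betti}
t=\beta_1+\beta_2+b\qquad\text{and}\qquad b>0.
\end{equation}
The first is the rank formula for $\partial:\ell^2T^2\to\ell^2T^1$. The second holds because $b$ equals the Euler characteristic of $\Theta\backslash\H^4$, which is positive. See \cite{Dod79} and \cite[Chapter 1]{Luc02}.

Apply Lemma \ref{lem:whitney} to a $\Theta$-equivariant smooth partition of unity subordinate to the open stars of $T$. We get a $\Theta$-equivariant chain map $I:C_*(\H^4)\to C_*(T)$ and a constant $C_0$ such that
\begin{equation}\label{eq:C0}
\|I(\tau)\|_1\leq C_0\area\tau\quad\text{for every geodesic triangle }\tau\subset\H^4.
\end{equation}

Finally, as $\Theta$ acts freely on $T^0$, we can fix an equivariant map $T^0\to\Theta$, $v\mapsto\theta_v$. Its fibers all have the same finite cardinality. The set
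$$S=\{\theta_v^{-1}\theta_w\mid v,w\text{ equal or adjacent in }T\}$$
is finite.

\subsection{Fields of operators and their dimension}

We recall the part of the dimension theory of \cite{Con79,Gab02} that we use. The group $\Pi=\Gamma\times\Theta$ acts on $G$ by $(\gamma,\theta)\cdot g=\gamma g\theta^{-1}$, preserving $\mu$. We consider countable $\Pi$-sets $X$ on which one factor acts freely and the other acts trivially. The sets $T^k$ and the set $E$ of \eqref{eq:lift} are examples. The action of $\Pi$ on $G\times X$ is then free and has a Borel fundamental domain. We endow $\Pi\backslash(G\times X)$ with the measure induced by $\mu$ and the counting measure.

A \emph{field of operators} $a:\ell^2X\to\ell^2Y$ is a family $(a_g)_{g\in G}$ of bounded operators such that $(g,x,y)\mapsto\langle a_gx,y\rangle$ is Borel and $\Pi$-invariant. A \emph{field of subspaces} is a family $W=(W_g)$ of closed subspaces such that $P_W$ is a field of operators. These notions are stable under products, adjoints, kernels, closures of images and polar decompositions. We set
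$$
\HS a^2=\int_{\Pi\backslash(G\times X)}\|a_gx\|^2\in[0,\infty],\qquad \dim W=\HS{P_W}^2 .
$$
The dimension is additive on orthogonal sums, hence monotone.

\begin{lemma}\label{lem:fields}
Let $a:\ell^2X\to\ell^2Y$ be a field of operators.
\begin{enumerate}
\item We have $\HS{a^*}=\HS a$. Composing $a$ on either side with a field of orthogonal projections does not increase $\HS a$.
\item For every field of subspaces $W\subset\ell^2X$, we have
$$\dim W=\dim(W\cap\ker a)+\dim\overline{aW}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Both $\HS a^2$ and $\HS{a^*}^2$ equal the integral of $\langle a_gx,y\rangle^2$ over $\Pi\backslash(G\times X\times Y)$. Composition with a projection on the left clearly does not increase the norm. Taking adjoints gives the case of the right.

For the second point, let $u$ be the partial isometry in the polar decomposition of $aP_W$. Its initial space is the orthogonal complement of $W\cap\ker a$ in $W$, and has dimension $\HS u^2$. Its final space is $\overline{aW}$, and has dimension $\HS{u^*}^2$.
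\end{proof}

\subsection{Cycles supported over a set}

Let $A\subset G$ be a Borel set with $\Gamma A=A$. We write $|A|$ for the measure of $\Gamma\backslash A$, and assume that it is finite. Right translations preserve this measure. We measure the boundary of $A$ by
$$|\partial A|=\max_{s\in S}|A\setminus As^{-1}|.$$
For $g\in G$, let $T_g$ be the full subcomplex of $T$ spanned by the vertices $v$ such that $g\theta_v\in A$. It represents the part of the leaf $g\H^4$ which lies over $A$. We have $T_{\gamma g\theta^{-1}}=\theta T_g$. So we get fields of subspaces $\mathcal C^k$ and $Z$, defined by
$$\mathcal C^k_g=\ell^2T_g^k\subset\ell^2T^k,\qquad Z_g=\mathcal C^2_g\cap\ker\partial .$$
A simplex $\sigma$ belongs to $T_g$ exactly when $g\in\bigcap_{v\in\sigma}A\theta_v^{-1}$. Modulo $\Gamma$, this set has measure at most $|A|$. When $\sigma\in T^2$, its measure is at least $|A|-2|\partial A|$. Summing over $\Theta\backslash T^2$, we obtain
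\begin{equation}\label{eq:cells}
t\,|A|-2t\,|\partial A|\leq\dim\mathcal C^2\leq t\,|A|.
\end{equation}

The first step of the strategy is the following lower bound.

\begin{proposition}\label{prop:lower}
For every field of subspaces $W\subset Z$, we have
$$\HS{P_{\mathcal H}P_W}^2\geq b\,|A|-2t\,|\partial A|-(\dim Z-\dim W).$$
\end{proposition}

\begin{proof}
For any field of subspaces $W'\subset\mathcal C^k$, Lemma \ref{lem:fields} gives
\begin{equation}\label{eq:boundaries}
\HS{P_{B_k}P_{W'}}^2\leq\HS{P_{B_k}P_{\mathcal C^k}}^2\leq\sum_{\sigma\in\Theta\backslash T^k}|A|\,\|P_{B_k}\sigma\|^2=\beta_k|A|.
\end{equation}
The field $\overline{\partial\mathcal C^2}$ is contained in both $\mathcal C^1$ and $B_1$. By \eqref{eq:boundaries}, its dimension is at most $\beta_1|A|$. With Lemma \ref{lem:fields} and \eqref{eq:cells}, this yields
$$\dim Z\geq(t-\beta_1)|A|-2t\,|\partial A|.$$
On the other hand, $W\subset B_2\oplus\mathcal H$. Using \eqref{eq:boundaries} again, we get
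$$\dim W=\HS{P_{B_2}P_W}^2+\HS{P_{\mathcal H}P_W}^2\leq\beta_2|A|+\HS{P_{\mathcal H}P_W}^2.$$
All these dimensions are finite. We subtract the two inequalities and use \eqref{eq:betti}.
\end{proof}

\section{The isoperimetric inequality}\label{sec:iso}

Let $\Gamma$ be torsion-free and admissible in dimension $d$. Using Proposition \ref{prop:models}, we fix a model of $\Gamma$, with $V=\Gamma$ if $d=4$, and $K$-bounded if $d\geq5$. Only after this choice do we realize $\Gamma$, in an arbitrary way, as a discrete subgroup of $G$. The numbers $m$ and $K$ are thus independent of the realization. Theorem \ref{thm:iso} will follow from its version for subsets of $G$.

\begin{proposition}\label{prop:sets}
There is a constant $\kappa$, depending only on $d$, on $m$ and (if $d\geq5$) on $K$, such that
$$|A|\leq\frac{4t}{b}\,|\partial A|+\kappa$$
for every Borel set $A=\Gamma A\subset G$ whose image in $\Gamma\backslash G$ is relatively compact. If $m=0$, one can take $\kappa=0$.
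\end{proposition}

\subsection{Projecting triangles on the leaves}

A discrete, torsion-free, virtually abelian subgroup of $G$ is trivial, parabolic or cyclic loxodromic. It therefore fixes a point of $\H^d\cup\partial\H^d$. So there is an equivariant map
$$f:V\to\H^d\cup\partial\H^d.$$
When $V=\Gamma$, we choose it with values in $\H^d$. Let $D_i$ be the geodesic triangle spanned by $f(\Delta_i)$. It may be degenerate or have ideal vertices. In all cases, $\area D_i\leq\pi$.

In the Klein model, the nearest point projection $p:\H^d\to\H^4$ is the linear orthogonal projection on $\R^4$. It commutes with $\Theta$, extends continuously to the closed ball, and maps the complement of $\partial\H^4$ into $\H^4$. Being linear, it maps a geodesic triangle onto the triangle spanned by the images of its vertices. At distance $r$ from $\H^4$, its differential has norm $1/\cosh r$ for the hyperbolic metrics.

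\begin{lemma}\label{lem:near}
For every $\eta>0$ there is a number $\nu(\eta)$, depending only on $\eta$ and $d$, with the following property. For every geodesic triangle $D$ of $\H^d$, possibly with ideal vertices, there is a Borel set $N=N\Theta\subset G$ such that
$$\mu(N/\Theta)\leq\nu(\eta)\qquad\text{and}\qquad\area p(g^{-1}D)\leq2\eta\quad\text{for all }g\notin N.$$
\end{lemma}

\begin{proof}
Choose $R>0$ with $\pi\leq\eta\cosh^2R$. Let $w(R)$ be the volume of the quotient by $\Theta$ of the closed $R$-neighborhood of $\H^4$. This quotient is compact, so $w(R)$ is finite. The function
$$\alpha(g)=\area\{x\in D\mid d(g^{-1}x,\H^4)\leq R\}$$
is right $\Theta$-invariant. By the Fubini theorem and the normalization of $\mu$,
$$\int_{G/\Theta}\alpha\,d\mu=w(R)\area D\leq\pi w(R).$$
So $N=\{\alpha>\eta\}$ satisfies $\mu(N/\Theta)\leq\nu(\eta):=\pi w(R)/\eta$. For $g\notin N$, we have
$$\area p(g^{-1}D)\leq\int_D\frac{dx}{\cosh^2d(g^{-1}x,\H^4)}\leq\alpha(g)+\frac{\pi}{\cosh^2R}\leq2\eta.\qedhere$$
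\end{proof}

\subsection{Factoring the cycles through the model}\label{sec:factor}

Let $A$ be as in Proposition \ref{prop:sets}. Write $A=\bigsqcup_{\gamma\in\Gamma}\gamma F$, with $F$ Borel and relatively compact. The set
$$\Sigma=\{\gamma\in\Gamma\mid\gamma F\cap FS\neq\emptyset\}\cup\{1\}$$
is finite. Choose a finite set $V_1\subset V$ which contains, for each simplex $\sigma$ of dimension at most $2$ with vertices in $\Sigma$, all the vertices occurring in $q(\sigma)$. In dimension $2$ we also require it to contain the vertices of $\gamma\Delta_i$ for each $(\gamma,i)$ occurring in $\widetilde q(\sigma)$.

Consider the set of $h\in G$ such that $h^{-1}f(V_1)$ meets $\partial\H^4$. It is empty if $d=4$, since $f$ then takes its values in $\H^4$. It has measure zero if $d\geq5$. Hence $F$ contains compact sets $F'$ which avoid it, with $\mu(F\setminus F')$ arbitrarily small. Replacing $A$ by $\Gamma F'$ changes $|A|$ and $|\partial A|$ by at most $\mu(F\setminus F')$. In the proof of Proposition \ref{prop:sets} we may therefore assume, keeping the same $\Sigma$ and $V_1$, that
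\begin{equation}\label{eq:compact}
\{p(h^{-1}f(w))\mid h\in F,\ w\in V_1\}\ \text{ is contained in a compact ball }Q\subset\H^4 .
\end{equation}

For a vertex $v$ of $T_g$, let $\gamma_g(v)$ be the element of $\Gamma$ such that $g\theta_v\in\gamma_g(v)F$. It is Borel in $g$, and $\gamma_{\gamma g\theta^{-1}}(\theta v)=\gamma\,\gamma_g(v)$. We record three properties.
\begin{enumerate}
\item[(a)] If $v,v'$ are adjacent in $T_g$, then $\gamma_g(v)^{-1}\gamma_g(v')\in\Sigma$. This follows from $\theta_v^{-1}\theta_{v'}\in S$.
\item[(b)] The fibers of $\gamma_g$ have bounded cardinality. Indeed, if $\gamma_g(v)=\gamma_g(v')$, then $\theta_v^{-1}\theta_{v'}$ lies in the finite set $\Theta\cap F^{-1}F$.
\item[(c)] The map $f_g:w\mapsto p(g^{-1}f(w))$ sends $\gamma_g(v)V_1$ into $\theta_vQ$. Indeed, $g^{-1}\gamma_g(v)=\theta_vh^{-1}$ for some $h\in F$, and \eqref{eq:compact} applies.
\end{enumerate}
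Let $V_g$ be the union of the sets $\gamma_g(v)V_1$. By (a), the chain map $q\circ\gamma_g$ takes its values in $C_*(V_g)$. By (c), we can then define a chain map $\Phi_g$ as the composition
$$
C_*(T_g)\xrightarrow{\ q\circ\gamma_g\ }C_*(V_g)\xrightarrow{\ f_g\ }C_*(\H^4)\xrightarrow{\ I\ }C_*(T).
$$
In degree $2$, it factors as $\Phi_g=\Psi_gJ_g$, where
$$J_g=\widetilde q\circ\gamma_g:C_2(T_g)\to\R[E],\qquad\Psi_g(\gamma,i)=I(f_g(\gamma\Delta_i)).$$
We use this formula for $\Psi_g$ when $(\gamma,i)$ occurs in some $J_g\sigma$, and set $\Psi_g(\gamma,i)=0$ otherwise. We also set $J_g\sigma=0$ for $\sigma\in T^2\setminus T_g^2$.

\begin{lemma}\label{lem:homotopy}
The maps $J_g$ and $\Psi_g$ extend to fields of operators
$$J:\ell^2T^2\to\ell^2E,\qquad\Psi:\ell^2E\to\ell^2T^2.$$
For every $g\in G$ and every $z\in Z_g$, we have $P_{\mathcal H}z=P_{\mathcal H}\Psi_gJ_gz$.
\end{lemma}

The bounds in the following proof depend on $A$ and on the realization of $\Gamma$. None of them enters the final estimate.

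\begin{proof}
Let $\sigma$ be a simplex of $T_g$ of dimension at most $2$, and let $v$ be one of its vertices. By (a), the chain $q(\gamma_g\sigma)$ is the translate by $\gamma_g(v)$ of a member of a fixed finite list of chains on $V_1$. In dimension $2$, likewise, $J_g\sigma$ is the translate by $\gamma_g(v)$ of a member of a fixed finite subset of $\R[E]$. Together with (b), this shows that the matrix of $J_g$ has bounded entries, and a bounded number of non-zero entries in each row and each column. So $J_g$ is bounded on $\ell^2$.

By (c), the simplices which occur in these chains are sent by $f_g$ to geodesic simplices of the ball $\theta_vQ$. By Lemma \ref{lem:whitney}, their images under $I$ have bounded norm and are supported at bounded distance from $\sigma$. Since $T$ is uniformly locally finite, the matrix of $\Psi_g$ has the same properties as that of $J_g$. So $\Psi_g$ is bounded too. The coefficients of both matrices are Borel and $\Pi$-invariant by construction.

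Call a linear map $C_k(T_g)\to C_l(T)$ \emph{controlled} if it sends each simplex $\sigma$ to a chain of bounded norm, supported at bounded distance from $\sigma$. Such a map extends to a bounded operator on $\ell^2$-chains. We have just seen that $\Phi_g$ is controlled.

The complex $T$ is contractible and has finitely many orbits of balls of a given radius centered at vertices. So for each $r$ there is $r'$ with the following property: every reduced cycle $c$ supported in a ball of radius $r$ bounds a chain of norm at most $r'\|c\|_1$, supported in the concentric ball of radius $r'$. Starting from $H_{-1}=0$, we can therefore construct controlled maps $H_k:C_k(T_g)\to C_{k+1}(T)$, for $k=0,1,2$, such that
$$\partial H_k\sigma=\sigma-\Phi_g\sigma-H_{k-1}\partial\sigma .$$
Indeed, at each step the right hand side is a reduced cycle of bounded norm, supported near $\sigma$. For $k=2$, the identity extends by continuity to $\ell^2T_g^2$. For $z\in Z_g$ it gives
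$$z-\Psi_gJ_gz=\partial H_2z\in B_2,$$
and $B_2$ is orthogonal to $\mathcal H$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:iso}}

We can now bound from above the quantity which Proposition \ref{prop:lower} bounds from below.

\begin{proof}[Proof of Proposition \ref{prop:sets}]
We keep the notation of Section \ref{sec:factor}, and first choose right $\Theta$-invariant sets $N_1,\dots,N_m\subset G$ and a number $\nu$ with $\mu(N_i/\Theta)\leq\nu$.
\begin{itemize}
\item If $d=4$, we take $N_i=G$ and $\nu=\vol(\Theta\backslash\H^4)$.
\item If $d\geq5$, we define $\eta>0$ by $t\,(2C_0K\eta)^2=b/2$. We take $\nu=\nu(\eta)$, and we let $N_i$ be given by Lemma \ref{lem:near} for the triangle $D_i$.
\end{itemize}
Let $Y\subset\ell^2E$ be the field of subspaces
$$Y_g=\ell^2\{(\gamma,i)\in E\mid\gamma^{-1}g\in N_i\}.$$
Its dimension is $\sum_i\mu(N_i/\Theta)\leq m\nu$. Set
$$W=Z\cap\ker(P_YJ),\qquad\Phi'=\Psi\,(1-P_Y)\,J.$$
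By Lemma \ref{lem:fields}, we have
\begin{equation}\label{eq:codim}
\dim Z-\dim W=\dim\overline{P_YJZ}\leq\dim Y\leq m\nu.
\end{equation}

We claim that
\begin{equation}\label{eq:far}
\HS{\Phi'}^2\leq\frac b2\,|A|.
\end{equation}
If $d=4$, then $\Phi'=0$. Suppose that $d\geq5$, and let $\sigma\in T_g^2$. The chain $\Phi'_g\sigma$ is a combination, of total weight at most $K$, of chains $\Psi_g(\gamma,i)$ with $\gamma^{-1}g\notin N_i$. Such a chain is the image under $I$ of the triangle $p(g^{-1}\gamma D_i)$, whose area is at most $2\eta$. By \eqref{eq:C0},
$$\|\Phi'_g\sigma\|\leq\|\Phi'_g\sigma\|_1\leq2C_0K\eta.$$
Moreover, $\Phi'_g$ vanishes on the simplices outside $T_g$. So $\HS{\Phi'}^2\leq(2C_0K\eta)^2\dim\mathcal C^2$, and \eqref{eq:far} follows from \eqref{eq:cells}.

The operators $\Psi J$ and $\Phi'$ agree on $W$. By Lemma \ref{lem:homotopy}, we have $P_{\mathcal H}P_W=P_{\mathcal H}\Phi'P_W$. Proposition \ref{prop:lower}, Lemma \ref{lem:fields}, \eqref{eq:codim} and \eqref{eq:far} now give
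$$b\,|A|-2t\,|\partial A|-m\nu\leq\HS{P_{\mathcal H}P_W}^2\leq\HS{\Phi'}^2\leq\frac b2\,|A|.$$
This is the proposition, with $\kappa=2m\nu/b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:iso}]
Write $M=\Gamma\backslash\H^d$ and set $A=\{g\in G\mid\Gamma go\in U\}$. Then $\Gamma\backslash A$ is compact and $|A|=\vol U$.

Let $u$ be a smooth compactly supported function on $M$, lifted to $\H^d$, and let $s\in S$. We bound $|u(gso)-u(go)|$ by the integral of $|\nabla u|$ along the segment $g[o,so]$. For each $x\in[o,so]$, the map $g\mapsto gx$ sends the measure of $\Gamma\backslash G$ to the volume of $M$. Therefore
$$\int_{\Gamma\backslash G}|u(gso)-u(go)|\,d\mu(g)\leq d(o,so)\int_M|\nabla u|.$$
Let $u$ tend in $L^1$ to the characteristic function of $U$, with $\int_M|\nabla u|$ tending to $\area\partial U$. We get $|A\setminus As^{-1}|\leq d(o,so)\area\partial U$. Proposition \ref{prop:sets} then gives the theorem, with
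$$C=\frac{4t}{b}\max_{s\in S}d(o,so).\qedhere$$
\end{proof}

\section{From isoperimetry to Hausdorff dimension}

It remains to remove the additive constant $\kappa$. This is the only place where we use that the volume is infinite.

\subsection{Domains with small boundary}

The following lemma is a standard application of the thick-thin decomposition, for which we refer to \cite[Chapter D]{BP92}.

\begin{lemma}\label{lem:small}
For each $d\geq3$ there is $c=c(d)>0$ such that every domain $U$ in a connected complete hyperbolic $d$-manifold $M$ of infinite volume satisfies
$$\area\partial U\geq c\min(1,\vol U).$$
\end{lemma}

\begin{proof}
Fix $r>0$ such that $3r$ is less than $1$ and less than the Margulis constant. Let $\ell:M\to(0,1]$ be the minimum of $1$ and of twice the injectivity radius. It is a $2$-Lipschitz function. Set $M_r=\{\ell\geq r\}$.

\textbf{The thick part is connected and non-compact.} The components of $\{\ell<r\}$ are tubes and cusps. Their closures are disjoint and form a locally finite family. In $\H^d$, the minimal displacement of the stabilizer of a tube increases strictly to infinity along each ray orthogonal to the axis. For a cusp, it increases strictly from $0$ to infinity along each geodesic leaving the parabolic point. So the boundary of each component is a quotient of $\R\times\mathbf S^{d-2}$ or of $\R^{d-1}$. It is non-empty and connected, and therefore so is $M_r$. If $M_r$ were compact, there would be finitely many components, each a tube or a cusp with compact cross-section. The volume of $M$ would then be finite.

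\textbf{The thin part.} Each component of $\{\ell<3r\}$ embeds isometrically in the quotient of $\H^d$ by an elementary group. On this quotient, the gradient of the distance to the axis, or of a Busemann function, is a unit vector field with divergence at least $1$. Hence $\int u\leq\int|\nabla u|$ for every function $u\geq0$ of bounded variation with compact support in $\{\ell<3r\}$. Let $\chi:M\to[0,1]$ be a $(2/r)$-Lipschitz function, equal to $1$ on $\{\ell\leq r\}$ and to $0$ on $\{\ell\geq2r\}$. Taking $u=\chi\mathbf 1_U$, we get
\begin{equation}\label{eq:thin}
\vol(U\setminus M_r)\leq\area\partial U+\frac2r\vol(U\cap M_r).
\end{equation}

\textbf{Conclusion.} For $x\in M_r$, the open ball $B(x,r/2)$ is embedded. Let $\phi(x)$ be the proportion of its volume which lies in $U$. The relative isoperimetric inequality in a hyperbolic ball gives $c_1=c_1(d)>0$ with
$$\area(\partial U\cap B(x,r/2))\geq c_1\min(\phi(x),1-\phi(x)).$$
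The function $\phi$ is continuous and vanishes outside a compact set. Suppose that it reaches $1/2$ or more. Since $M_r$ is connected and non-compact, it then takes the value $1/2$, and $\area\partial U\geq c_1/2$.

Otherwise, cover $M_r$ by the balls of radius $r/2$ centered at a maximal $(r/2)$-separated subset of $M_r$. The multiplicity of this cover is bounded in terms of $d$. Summing the relative inequalities gives $\vol(U\cap M_r)\leq c_2\area\partial U$, with $c_2=c_2(d)$. Together with \eqref{eq:thin}, this bounds $\vol U$ by a constant times $\area\partial U$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap} and of the corollaries}

We use Cheeger's inequality \cite{Che70} in the following form. If $\area\partial U\geq h\vol U$ for all domains $U$ contained in an open subset of a Riemannian manifold, then the bottom of the Dirichlet spectrum of this open subset is at least $h^2/4$.

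\begin{proof}[Proof of Theorem \ref{thm:gap}]
We may assume that $\Gamma$ has a discrete faithful representation. By Selberg's lemma, it has a torsion-free subgroup of finite index, which we fix independently of $\rho$. This subgroup is admissible. Passing to it changes neither the critical exponent nor the property of being a lattice. So we may assume that $\Gamma$ is torsion-free.

Suppose that $M=\rho(\Gamma)\backslash\H^d$ has infinite volume, and let $U\subset M$ be a domain. If $\vol U\leq1$, Lemma \ref{lem:small} gives $\vol U\leq c^{-1}\area\partial U$. If $\vol U>1$, it gives $\area\partial U\geq c$, and Theorem \ref{thm:iso} yields $\vol U\leq(C+\kappa/c)\area\partial U$. In both cases,
$$\area\partial U\geq h\vol U,\qquad\text{where }h=\Big(C+\frac{1+\kappa}{c}\Big)^{-1}.$$
The number $h$ depends only on $\Gamma$ and $d$, and $\lambda_0(M)\geq h^2/4$. Let $\delta=\delta(\rho(\Gamma))$. By \eqref{eq:sullivan}, either $\delta\leq(d-1)/2$ or $(d-1)(d-1-\delta)\geq h^2/4$. The theorem holds with
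$$\epsilon=\min\Big(\frac{d-1}{2},\ \frac{h^2}{4(d-1)}\Big).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
The groups $\Gamma_j$ are convex cocompact, so the group to which they are isomorphic is word hyperbolic. None of them is a lattice, because $\Lambda_{\Gamma_j}\neq\partial\H^d$. By Theorem \ref{thm:gap}, we have $\Hdim\Lambda_{\Gamma_j}=\delta(\Gamma_j)\leq d-1-\epsilon$, with $\epsilon>0$ independent of $j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ess}]
Set $h_d=\min(c,1/(2C))$. Call a domain $U$ \emph{bad} if $\area\partial U<h_d\vol U$. By Lemma \ref{lem:small}, a bad domain has volume greater than $1$. If $U$ is a disjoint union of bad domains, Theorem \ref{thm:iso} gives $\vol U\leq\frac12\vol U+\kappa$. So a family of disjoint bad domains has at most $2\kappa$ members.

The union $U_0$ of a maximal family is therefore compact, and $M\setminus U_0$ contains no bad domain. By Cheeger's inequality, the bottom of the Dirichlet spectrum of $M\setminus U_0$ is at least $h_d^2/4$. Removing a domain does not change the essential spectrum \cite{DL79}, which proves the corollary.
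\end{proof}

\begin{remark}\label{rem:free}
For a free group, the geodesic paths in the Cayley tree define a bounded model with $V=\Gamma$ and $m=0$. Then $\kappa=0$, and the constant $\epsilon$ above depends only on $d$.
\end{remark}

\end{document}
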